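\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sO}{\mathsf O}
\newcommand{\sT}{\mathsf T}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Coal}{\mathsf{Coal}}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\Cov}{Cov}
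\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The dynamics on the directed landscape]
{The dynamics on the directed landscape is unique, Markov and mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bhatia recently showed that Brownian last passage percolation under the
Ornstein--Uhlenbeck dynamics has non-trivial subsequential scaling limits at
the time scale $n^{-1/3}$. We prove that the whole sequence converges. The
limit is a reversible Markov process on directed landscapes, and its Dirichlet
form is given explicitly by overlaps of geodesics. We also prove that this
process is mixing, with an almost polynomial bound on correlations. As a
consequence, passage times at dynamical times zero and $t_n$ decorrelate if and
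only if $n^{1/3}t_n\to\infty$. Uniqueness and the Markov property come from
perturbing one thin slab at a time. Mixing comes from a differential inequality
that bounds the covariance by its own derivative.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In last passage percolation (LPP), one studies the largest weight that a
directed path between two points can gather from a random environment, and the
geodesics which attain it. For Brownian LPP (BLPP), the field of these passage
values converges under KPZ scaling to the directed landscape of Dauvergne,
Ortmann and Vir\'ag \cite{DOV22}.

Running the Ornstein--Uhlenbeck (OU) dynamics on the environment turns this
field into a stationary process. Ganguly and Hammond \cite{GH24} showed that a
geodesic of length $n$ changes macroscopically at time $n^{-1/3}$, up to a
subpolynomial factor. Bhatia \cite{Bha26a} removed that factor. He deduced that
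the process of rescaled fields, which is tight on this time scale, has only
non-constant subsequential limits. He then asked whether the limit is unique,
whether it is Markov, whether it can be built from the geometry of the
landscape, and whether it forgets its initial state.

In this paper we give positive answers to these questions. The limit is the
Markov process whose energy is measured by the overlap of geodesics in a single
static landscape, so that it can be defined without reference to BLPP. Its
states at distant times are asymptotically independent, and this determines the
exact threshold for noise sensitivity of passage times in BLPP. Our description
of the limit is through a Dirichlet form and is not a pathwise construction. We
do not address the remaining question of \cite{Bha26a}, on the induced
evolution of the Airy line ensemble.

\subsection{Dynamics and noise sensitivity}

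Noise sensitivity was introduced in \cite{BKS99}. For critical planar
percolation, the sharp threshold was found by Garban, Pete and Schramm
\cite{GPS10}, who also proved that dynamical percolation has a Markovian scaling
limit \cite{GPS18}. Tassion and Vanneuville \cite{TV23} later obtained the
threshold from differential inequalities. Our results are the counterparts of
these theorems for BLPP.

In LPP, one has to distinguish the geodesic from its weight. Chatterjee's
identity \cite{Cha14} writes the covariance of the weights at times $0$ and $t$
as the integral of the expected overlap over all times after $t$. This shows at
once that the overlap is small at supercritical times \cite{GH24}. It does not
show that the covariance is small, since a tiny overlap may persist for a very
long time. The best previous result on the weight that we know of is due to
Ahlberg, Hillairet and Toropova \cite{AHT26}, who use influences to prove
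decorrelation for $t\gg1/\log n$ in geometric LPP under a resampling dynamics.
They point to $n^{-1/3}$ as the expected threshold. In the continuum, the
directed landscape is a black noise \cite{HP24,GGH26}. That is a property of
the static field, and it does not specify a time scale.

\subsection{The model}

Let $B_i^t(x)$, for $i\in\ZZ$ and $t,x\in\RR$, be the stationary OU
environment. Thus the rows $i$ are independent centred Gaussian fields, each
$B_i^t$ is a standard two-sided Brownian motion, and
$\EE B_i^s(x)B_i^t(y)=e^{-|t-s|}\EE B_i^0(x)B_i^0(y)$. A \emph{staircase} from
$(x,i)$ to $(y,j)$ is given by $x=z_{i-1}\le z_i\le\dots\le z_j=y$. It covers
$[z_{m-1},z_m]$ on row $m$, \emph{departs} from that row at $z_m$, and has
weight $\sum_m(B_m^t(z_m)-B_m^t(z_{m-1}))$. The largest weight is denoted by
$T_{(x,i)}^{(y,j),t}$. For fixed endpoints and time, the maximising staircase
is almost surely unique.

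Let $\RR^4_\uparrow=\{(x,s;y,t):s<t\}$. We call $[s,t]$ the \emph{lifetime} and
$t-s$ the \emph{duration} of $u=(x,s;y,t)$. At rescaled dynamical time $\tau$,
put
\[
 L_n^\tau(u)=n^{-1/3}\Bigl(
 T_{(ns+2n^{2/3}x,\,\lfloor ns\rfloor+1)}
  ^{(nt+2n^{2/3}y,\,\lfloor nt\rfloor),\,\tau n^{-1/3}}
 -2n(t-s)-2n^{2/3}(y-x)\Bigr),
\]
and let $\Gamma_u^\tau$ be the corresponding geodesic. The \emph{rows of the
slab} $I=[s,t]$ are the integers in $(ns,nt]$. With this convention, adjacent
slabs use disjoint rows and the metric composition law holds exactly. The
interpolated field of \cite{Bha26a} differs from $L_n^\tau$ only by moving
endpoints by $O(n^{-2/3})$ and the centring by $O(n^{-1/3})$. Since that field
is tight, the two have the same limits in the local uniform topology.

For $S\subset\RR\times\ZZ$, let $|S|_n$ be its horizontal length divided by
$n$, and let $|S|_{n,I}$ be the contribution of the rows of $I$. If $z$ is the
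departure of $\Gamma^\tau_u$ from row $\lfloor ns'\rfloor$, we write
$\Gamma^\tau_u(s')=(z-ns')/(2n^{2/3})$.

\subsection{The limiting dynamics}

Let $\cL$ be the directed landscape, let $\mathsf P$ be its law on
$C(\RR^4_\uparrow)$, and put $\cH=L^2(\mathsf P)$. For fixed $u$, let $\gamma_u$
be its almost surely unique geodesic. The overlap $|\gamma\cap\gamma'|$ of two
paths is the Lebesgue measure of $\{s:\gamma(s)=\gamma'(s)\}$. Let
$\cC\subset\cH$ be the algebra of \emph{cylinder functions}
$F=f(\cL(u_1),\dots,\cL(u_m))$, where $f$ is smooth and bounded together with
all its derivatives. For such an $F$, and $G=g(\cL(v_1),\dots,\cL(v_{m'}))$,
define
\begin{equation}\label{eq:form}
 \cE(F,G)=\sum_{i,j}\EE\bigl[\partial_if\;\partial_jg\;
                 |\gamma_{u_i}\cap\gamma_{v_j}|\bigr].
\end{equation}

\begin{theorem}[Uniqueness and the Markov property]\label{thm:limit}
The form $(\cE,\cC)$ is well defined and closable in $\cH$. Let $A\ge0$ be the
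self-adjoint operator of its closure. As $n\to\infty$, the process
$(L_n^\tau)_{\tau\in\RR}$ converges in law, locally uniformly on
$\RR\times\RR^4_\uparrow$. The limit $(\cL^\tau)_{\tau\in\RR}$ is the continuous
stationary Markov process with marginal $\mathsf P$ and semigroup
$Q_\tau=e^{-\tau A}$. For every $\lambda>0$, it has the same law as
\begin{equation}\label{eq:scaling}
 (\tau;x,s;y,t)\longmapsto
 \lambda^{-1}\cL^{\tau/\lambda}(\lambda^2x,\lambda^3s;\lambda^2y,\lambda^3t).
\end{equation}
\end{theorem}

\subsection{Decorrelation beyond the critical time scale}

Write $\gamma_u^\tau$ for the geodesics of $\cL^\tau$. With $u_0=(0,0;0,1)$, set
\[
 V(\tau)=\Cov\bigl(\cL^0(u_0),\cL^\tau(u_0)\bigr),\qquad
 \sO(\tau)=\EE|\gamma_{u_0}^0\cap\gamma_{u_0}^\tau|.
\]

\begin{theorem}[Mixing]\label{thm:mixing}
As $\tau\to\infty$, the pair $(\cL^0,\cL^\tau)$ converges in law to two
independent directed landscapes. There is $c>0$ such that, for all large $\tau$,
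\begin{equation}\label{eq:rate}
 0<V(\tau)\le\tau^{-c/(\log\log\tau)^{30}}.
\end{equation}
Moreover, for all $u,v\in\RR^4_\uparrow$ and $\tau\ge0$,
\begin{equation}\label{eq:covlimit}
 \Cov\bigl(\cL^0(u),\cL^\tau(v)\bigr)
 =\int_\tau^\infty\EE|\gamma_u^0\cap\gamma_v^\sigma|\,d\sigma.
\end{equation}
\end{theorem}

We do not expect the rate in \eqref{eq:rate} to be optimal. The threshold that
it gives for BLPP is exact.

\begin{corollary}[Sharp noise sensitivity]\label{cor:sharp}
Let $t_n\ge0$ and $\tau_n=n^{1/3}t_n$. The correlation of
$T_{(0,0)}^{(n,n),0}$ and $T_{(0,0)}^{(n,n),t_n}$ tends to zero if and only if
$\tau_n\to\infty$. In that case, $(L_n^0,L_n^{\tau_n})$ converges in law to two
independent directed landscapes.
\end{corollary}

\subsection{Outline of the proof}

The Markov property could fail if information that is lost in the scaling limit
influenced the later evolution of the landscape. Let $Q_\tau$ describe the
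two-time law of a subsequential limit. The effect of the lost information is
measured by the nonnegative operator $Q_{2\tau}-Q_\tau^2$. Cut the plane into
slabs $I$ of height $\eps$. These evolve independently, so $Q_\tau$ is a tensor
product, as in Tsirelson's theory of noises \cite{Tsi04}. The defect is then at
most the sum of the defects of the slabs. The defect of one slab is bounded by
the squared \emph{drift} of an observable when only that slab evolves, and this
is $o(\eps)$ if geodesics keep most of their length inside the slab. They do so
because the effective time $\tau\eps^{1/3}$ is small. This use of subcriticality
at fine scales, together with twin-peak estimates, comes from
\cite{GH24,Bha26a}. A second comparison, again slab by slab, shows that
cylinder functions form a core, and this gives uniqueness. Thin slabs were used
for static questions about the landscape in \cite{HP24,DZ24}.

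For Theorem~\ref{thm:mixing}, we work at the height $\eps=\tau^{-3}$ at which
time $\tau$ is critical. Let $p$ be the probability that the geodesics at times
$0$ and $2\tau$ are within $\eps^{2/3}$ of each other at a typical height. There
are three steps.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \emph{Covariance forces proximity (Lemma~\ref{lem:ES}).} Resampling a box
of size $\eps^{2/3}\times\eps$ lowers the passage value by about $\eps^{1/3}$ at
most, and only if the geodesic visits it. The Efron--Stein inequality gives
$V(2\tau)\lesssim\eps^{-1/3}p=\tau p$. Block resampling and geodesic overlap
are combined for a different purpose in \cite{BSS26}.
\item \emph{Proximity forces overlap (Lemma~\ref{lem:lower}).} Geodesics
crossing a box are funnelled into a few routes, and these routes survive for
time $\tau$. The Markov property and Cauchy--Schwarz give
$p\lesssim\sO(2\tau)$.
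\item \emph{Proximity is not caused by an atypical box
(Proposition~\ref{prop:transfer}).} Both steps need the box to look typical
even on the rare event that both geodesics visit it. We show this by comparing
geodesics with near-geodesics over a sequence of scales.
\end{enumerate}
Since $\sO=-V'$, we obtain $V\lesssim-\tau V'$ up to a power of $\log\log\tau$,
which integrates to \eqref{eq:rate}.

\subsection{Scales and parameters}\label{sec:scales}

The values of the positive constants $c,C$ vary between occurrences. In
Sections~\ref{sec:limit} and~\ref{sec:slabs}, $\tau$ is fixed, $1/\eps$ is an
integer, and $n\to\infty$ before $\eps\downarrow0$. In
Sections~\ref{sec:mixing} and~\ref{sec:near}, $\tau$ is sufficiently large,
constants do not depend on it, and
\begin{equation}\label{eq:scales}
 r=\tau^{-1},\qquad \eps=r^3,\qquad \Lambda=\log\tau,\qquad
 k=(\log\Lambda)^3,\qquad \zeta=e^{-(\log\Lambda)^{5/4}}.
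\end{equation}
There, a quantity bounded by $Ce^{-c\Lambda^{3/2}}$ is called \emph{negligible}
and is denoted by $\negl$. It is smaller than every power of $r$, while $\zeta$
is smaller than every power of $1/\Lambda$.

\medskip
\noindent\textbf{Organisation.}
Section~\ref{sec:limit} states the external inputs and proves
Theorem~\ref{thm:limit} from a thin-slab estimate, which is established in
Section~\ref{sec:slabs}. Section~\ref{sec:mixing} proves
Theorem~\ref{thm:mixing} and Corollary~\ref{cor:sharp} from the estimate in step
(3), and Section~\ref{sec:near} proves that estimate.
Appendix~\ref{app} records how parameters are chosen and where the inputs enter.

\section{Uniqueness and the Markov property}\label{sec:limit}

\subsection{Static and dynamical inputs}

Write $d(x,s;y,t)=-(x-y)^2/(t-s)$. The \emph{restriction} of a field to an
interval $I$ consists of its values with $s,t\in I$. The landscape has
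independent restrictions to intervals with disjoint interiors, and it satisfies
$\cL(p;q)=\max_z[\cL(p;z,s')+\cL(z,s';q)]$ at each intermediate time $s'$. The
law of $\cL-d$ is invariant under translations and shears of the plane, and that
of $\cL$ under the static version of \eqref{eq:scaling}
\cite[Lemma 10.2]{DOV22}.

\begin{lemma}[Landscape estimates; \cite{DOV22,DSV22}]\label{lem:static}
\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item There is a random $\mathsf C$ with $\PP(\mathsf C>m)\le Ce^{-cm^{3/2}}$
such that, for every $u$, of duration $\ell$ say,
\[
 |\cL(u)-d(u)|\le\mathsf C\,\ell^{1/3}
 \log^{4/3}\bigl(2(\|u\|+2)^{3/2}/\ell\bigr)\log^{2/3}(\|u\|+2).
\]
On compact sets, $\cL$ is H\"older continuous in $x,y$ with every exponent below
$1/2$. Also, $\PP(\cL(u_0)>m)\ge ce^{-Cm^{3/2}}$ for $m\ge0$.
\item There is a random $\mathsf C'$ with $\PP(\mathsf C'>m)\le Ce^{-cm^3}$
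such that
$|\gamma_{u_0}(s+\ell)-\gamma_{u_0}(s)|\le\mathsf C'\ell^{2/3}\log^{1/3}(2/\ell)$
whenever $0\le s<s+\ell\le1$.
\item Almost surely, whenever $u_j\to u$ and $\pi_j$ is a geodesic for $u_j$, a
subsequence of $\pi_j$ converges uniformly to a geodesic $\pi$ for $u$. If
$\pi$, or else every $\pi_j$, is the only geodesic between its endpoints, then
along this subsequence $\{\pi_j=\pi\}$ is an interval converging to the lifetime
of $u$.
\end{enumerate}
\end{lemma}

Part (a) combines \cite[Corollary 10.7, Proposition 10.5]{DOV22} with the
Tracy--Widom tail, and (b) is \cite[Proposition 12.3]{DOV22}. Part (c) is
\cite[Lemmas 3.1 and 3.3]{DSV22}, in the form of \cite[Lemma B.12]{BSS22}; it
rests on \cite{BGH22}.

\begin{lemma}[Static convergence; {\cite[Theorems 1.5 and 1.8]{DOV22},
\cite[Theorems 1.5--1.8]{DZ21}}]\label{lem:conv}
For fixed $u$, all moments of $L_n^0(u)$ stay bounded as $n\to\infty$. The field
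$L_n^0$ converges in law to $\cL$, locally uniformly, jointly with the rescaled
maximal weights of tuples of disjoint staircases having ordered endpoints on two
common rows. The limit of the latter is continuous in the endpoints, which may
coincide. It equals the largest total $\cL$-length of a tuple of paths that are
disjoint away from their endpoints, and this maximum is attained. In any
coupling where these convergences are almost sure, $\Gamma_u^0\to\gamma_u$
uniformly, almost surely, for each fixed $u$.
\end{lemma}

We call such a coupling a \emph{convergent coupling}. By Skorokhod's theorem, it
can be arranged along a subsequence for finitely many jointly distributed
Brownian environments at once, together with countably many bounded random
variables.

\begin{lemma}[Dynamical inputs; \cite{Bha26a,Bha25}]\label{lem:dyn}
\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The process $(L_n^\tau)_{\tau\in\RR}$ is tight. Its subsequential limits
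are continuous, stationary and reversible, with marginal $\mathsf P$.
\item There is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that,
for $u$ of duration $\ell$,
\[
 \limsup_{n\to\infty}\EE|\Gamma_u^0\setminus\Gamma_u^\tau|_n
 \le\ell\,\omega(\tau\ell^{1/3}).
\]
\item Let $u=(p;q)$ and $Y(x)=L_n^0(p;x,s')+L_n^0(x,s';q)$. For small $w>0$ and
small $\lambda/\sqrt w>0$, uniformly for $s'$ in a compact subset of the open
lifetime of $u$,
\[
 \limsup_{n\to\infty}
 \PP\bigl(\exists x:\ |x-\Gamma_u^0(s')|\ge w,\ Y(x)\ge\max Y-\lambda\bigr)
 \le C(\lambda/\sqrt w)^{1/2}.
\]
\end{enumerate}
\end{lemma}

Parts (a) and (b) are \cite[Theorems 1 and 2]{Bha26a}. Part (c) is
\cite[Proposition 82]{Bha25}, restated in \cite[Section 5.2]{Bha26a}. The last
two are given there for endpoints $(0,0)$ and $(n,n)$. Translation and
horizontal Brownian scaling preserve the OU law and give general endpoints.

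We now let only the rows of an interval $I$ evolve, allowing $I=\RR$. The
superscript ${\tau,I}$ refers to the environment that equals
$B^{\tau n^{-1/3}}$ on these rows and $B^0$ on the others. Let $P_\tau^I$ be the
corresponding self-adjoint semigroup, and write $P_\tau=P_\tau^\RR$. For
$\Phi=f(L_n(u_1),\dots,L_n(u_m))$, where $f$ has bounded continuous derivatives,
set
\[
 \nabla\Phi=\sum_i\partial_if\,\ind_{\Gamma_{u_i}}
 \in L^2(\RR\times\ZZ,|\cdot|_n),
\]
and let $\nabla_I\Phi$ be its restriction to the rows of $I$. For $F\in\cC$, we
write $F_n$ for the same function of $L_n$.

\begin{lemma}[Gaussian identities]\label{lem:gauss}
For such $\Phi,\Psi$ and $0\le\tau\le\tau'\le\infty$,
\begin{equation}\label{eq:cov}
 \langle\Phi,(P^I_\tau-P^I_{\tau'})\Psi\rangle
 =\int_\tau^{\tau'}e^{-\sigma n^{-1/3}}\,
   \EE\langle\nabla_I\Phi^0,\nabla_I\Psi^{\sigma,I}\rangle\,d\sigma.
\end{equation}
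If $\Phi=\Psi$, the expectation is nonnegative and nonincreasing in $\sigma$.
For $p\ge2$,
\begin{equation}\label{eq:rotation}
 \EE|\Phi^{\tau,I}-\Phi^0|^p\le C_p\,\tau^{p/2}\,\EE\|\nabla_I\Phi\|^p.
\end{equation}
\end{lemma}
\begin{proof}
The Malliavin derivative of $L_n(u)$ is $n^{-1/3}\ind_{\Gamma_u}$. Thus
\eqref{eq:cov} and the monotonicity are the standard OU identities of
\cite{Cha14} and \cite[Section 4]{GH24}, applied given the rows outside $I$.
The bound \eqref{eq:rotation} follows from the Maurey--Pisier rotation argument;
compare \cite[Theorem 5]{Bha26b}. On the rows of $I$, interpolate by
$B\cos\theta+\tilde B\sin\theta$, where $\tilde B$ is an independent copy, for
$0\le\theta\le\arccos e^{-\tau n^{-1/3}}\le\sqrt{2\tau}\,n^{-1/6}$. Given the
interpolated environment, $\partial_\theta\Phi$ is a centred Gaussian with
variance $n^{1/3}\|\nabla_I\Phi\|^2$. Minkowski's inequality concludes.
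\end{proof}

\begin{lemma}[Static overlaps]\label{lem:staticoverlap}
In a convergent coupling,
$|\Gamma_u^0\cap\Gamma_v^0|_n\to|\gamma_u\cap\gamma_v|$ almost surely, for
fixed $u,v$.
\end{lemma}
\begin{proof}
On the rows of $[s',t']$, a geodesic $\Gamma$ has length
\begin{equation}\label{eq:length}
 |\Gamma|_{n,[s',t']}=t'-s'+2n^{-1/3}(\Gamma(t')-\Gamma(s'))
 \longrightarrow t'-s'.
\end{equation}
On a compact interval where $\gamma_u\ne\gamma_v$, the two staircases are
eventually disjoint. This gives the upper bound, by an argument that applies
equally to geodesics in different environments.

By uniqueness, $\{\gamma_u=\gamma_v\}$ is an interval. Let $[s',t']$ lie in its
interior, and suppose that the staircases are disjoint on the rows of $[s',t']$
for infinitely many $n$. The two-path weight between their endpoints in this
slab is then the sum of the two passage values. By Lemma~\ref{lem:conv}, there
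are two paths from $p=(\gamma_u(s'),s')$ to $q=(\gamma_u(t'),t')$ with disjoint
interiors and total length $2\cL(p;q)$. Both are geodesics, which contradicts
the uniqueness of $\gamma_u$. Hence the staircases eventually meet near each end
of $\{\gamma_u=\gamma_v\}$. By their own uniqueness they agree in between, and
\eqref{eq:length} gives the lower bound.
\end{proof}

\subsection{The thin-slab input}

Let $\cP_\eps=\{[j\eps,(j+1)\eps]:j\in\ZZ\}$. The following estimate is proved
in Section~\ref{sec:slabs}. Note that each term refers to a different
perturbation, and that $\tau$ need not be small.

\begin{proposition}[Stability in thin slabs]\label{prop:thin}
For every $u$ and $\tau\ge0$,
\[
 \lim_{\eps\downarrow0}\limsup_{n\to\infty}\sum_{I\in\cP_\eps}
 \EE|\Gamma_u^0\,\triangle\,\Gamma_u^{\tau,I}|_{n,I}=0.
\]
\end{proposition}

We use it through two consequences. For $F\in\cC$, the squared norm
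$\|\nabla_IF_n^0-\nabla_IF_n^{\tau,I}\|^2$ is at most
\[
 C_F\sum_i|\Gamma_{u_i}^0\triangle\Gamma_{u_i}^{\tau,I}|_{n,I}
 +C_F\sum_{i,j}|\Gamma_{u_i}^0|_{n,I}\,
   \bigl(1\wedge|L_n^0(u_j)-L_n^{\tau,I}(u_j)|^2\bigr).
\]
By \eqref{eq:rotation} and \eqref{eq:length}, the mean of the second term is at
most $C_F\tau(|I|\wedge1)^2+o(1)$. Taking $I=\RR$, Lemma~\ref{lem:dyn}(b) gives
\begin{equation}\label{eq:gradstable}
 \lim_{\tau\downarrow0}\limsup_{n\to\infty}
 \EE\|\nabla F_n^0-\nabla F_n^\tau\|^2=0.
\end{equation}
Next, let $g(\sigma)$ be the integrand in \eqref{eq:cov} for $\Phi=\Psi=F_n$.
Since it is nonincreasing,
\[
 \|(1-P_\tau^I)F_n\|^2=\int_0^\tau\bigl(g(\sigma)-g(\sigma+\tau)\bigr)d\sigma
 \le\frac\tau2\,\EE\|\nabla_IF_n^0-\nabla_IF_n^{2\tau,I}\|^2+O(n^{-1/3}).
\]
Only $O(1/\eps)$ slabs contribute, so Proposition~\ref{prop:thin} yields
\begin{equation}\label{eq:drift}
 \lim_{\eps\downarrow0}\limsup_{n\to\infty}
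 \sum_{I\in\cP_\eps}\|(1-P_\tau^I)F_n\|^2=0.
\end{equation}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit} assuming
Proposition~\ref{prop:thin}]
Fix a subsequence along which $(L_n^\tau)$ converges to a process $(\cL^\tau)$.
Define self-adjoint operators $0\le Q_\tau\le1$ on $\cH$ by
$\langle F,Q_\tau G\rangle=\EE F(\cL^0)G(\cL^\tau)$.

Let $\cH_I$ be the subspace of functions of the restriction to $I$. For a finite
partition of $\RR$ into intervals, independence and metric composition give
$\cH=\bigotimes_I\cH_I$. The restrictions of the whole process to these
intervals are independent, because this is so for each $n$. Hence
$Q_\tau=\prod_IQ_\tau^I$, where $Q_\tau^I$ acts as $Q_\tau$ on $\cH_I$ and as
the identity on the other factors. Any limit point of $(L_n^0,L_n^{\tau,I})$ is
a pair of directed landscapes, and is therefore determined by its restrictions
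to $I$ and to the two complementary half-lines. It follows that
\begin{equation}\label{eq:weak}
 \langle F_n,P_\tau^IG_n\rangle\longrightarrow\langle F,Q_\tau^IG\rangle,
 \qquad F,G\in\cC.
\end{equation}
Below, $N$ is an integer such that the cylinder functions under consideration
lie in $\cH_{[-N,N]}$, and $I$ ranges over the slabs of $\cP_\eps$ in $[-N,N]$.

\smallskip
\noindent\textbf{Step 1. The Markov property.}
Put $X_I=Q_{2\tau}^I$ and $Y_I=(Q_\tau^I)^2$. Passing to the limit in
$\langle G_n,P^I_\tau F_n\rangle^2\le\|G_n\|^2\langle F_n,P^I_{2\tau}F_n\rangle$
gives $0\le Y_I\le X_I\le1$. Operators belonging to different slabs commute, so
\[
 0\le\prod_IX_I-\prod_IY_I
 =\sum_I(X_I-Y_I)\prod_{I'<I}X_{I'}\prod_{I'>I}Y_{I'}
 \le\sum_I(X_I-Y_I)\le\sum_I(1-2Q_\tau^I+Q_{2\tau}^I).
\]
The last inequality holds because $(1-Q_\tau^I)^2\ge0$. By \eqref{eq:weak},
\begin{equation}\label{eq:second}
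 \langle F,(1-2Q_\tau^I+Q_{2\tau}^I)F\rangle=\lim_n\|(1-P_\tau^I)F_n\|^2 .
\end{equation}
Thus \eqref{eq:drift} shows that $Q_{2\tau}=Q_\tau^2$. Expanding the square, we
deduce that
\begin{equation}\label{eq:strong}
 \|P_\tau F_n-H_n\|\longrightarrow\|Q_\tau F-H\|,\qquad F,H\in\cC.
\end{equation}

For functions $\Phi_n$ of the environment and $G\in\cH$, write
$\Phi_n\rightsquigarrow G$ if
\[
 \inf_{H\in\cC}\Bigl(\|G-H\|+\limsup_n\|\Phi_n-H_n\|\Bigr)=0.
\]
This implies $\EE\Phi_n\to\EE G$ and $F_n\Phi_n\rightsquigarrow FG$ for
$F\in\cC$. By \eqref{eq:strong} and contractivity, it also implies
$P_\tau\Phi_n\rightsquigarrow Q_\tau G$. The Markov property of the OU
environment and induction now give, for $F^{(i)}\in\cC$ and
$\tau_0<\dots<\tau_m$,
\[
 \EE\prod_{i=0}^mF^{(i)}(\cL^{\tau_i})
 =\bigl\langle F^{(0)},Q_{\tau_1-\tau_0}\bigl(F^{(1)}\cdots
      Q_{\tau_m-\tau_{m-1}}F^{(m)}\bigr)\bigr\rangle.
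\]
So $(\cL^\tau)$ is Markov and $(Q_\tau)$ is a semigroup. It is strongly
continuous because the paths are continuous. Write $Q_\tau=e^{-\tau A}$ and
$Q_\tau^I=e^{-\tau A_I}$. The $A_I$ commute, and $A=\sum_IA_I$ on
$\cH_{[-N,N]}$. At this point, $A$ might still depend on the subsequence.

\smallskip
\noindent\textbf{Step 2. The form on cylinder functions.}
By \eqref{eq:cov}, \eqref{eq:gradstable} and Lemma~\ref{lem:staticoverlap},
\[
 \lim_{\tau\downarrow0}\tau^{-1}\langle F,(1-Q_\tau)F\rangle
 =\lim_n\EE\|\nabla F_n\|^2=\cE(F,F),\qquad F\in\cC.
\]
Hence the closed form of $A$ extends $(\cE,\cC)$, which is therefore well
defined and closable. Let $\cD$ be the domain of its closure. We must show that
$\cD$ is the entire form domain of $A$.

\smallskip
\noindent\textbf{Step 3. Cutting cylinder functions at slab boundaries.}
Let $\bar A_I$ be the operator on $\cH_I$ obtained by closing $\cE$ on the
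cylinder functions whose lifetimes all lie in $I$. Extend it by tensoring with
the identity. Its form is a restriction of that of $A_I$, whence
\begin{equation}\label{eq:resolvent}
 (1+\bar A_I)^{-1}\le(1+A_I)^{-1}.
\end{equation}
Let $\bar A^\eps=\sum_I\bar A_I$ on $\cH_{[-N,N]}$. Its form domain $\cD_\eps$
has a core consisting of sums of products of single-slab cylinder functions.
Thus $\cD_\eps\subset\cD$, and the forms of $\bar A^\eps$ and $A$ agree on
$\cD_\eps$.

We claim that $\cD_\eps$ contains every $F=f(\cL(u_1),\dots,\cL(u_m))\in\cC$
with lifetimes in $[-N,N]$. If each lifetime lies in one slab, approximate $f$
and its gradient, boundedly and pointwise, using sums of products. In general,
each $\cL(u_i)$ is the supremum, over rational crossing points of the slab
boundaries, of a sum of single-slab values. Enumerate these sums as
$S_1,S_2,\dots$ and replace $\cL(u_i)$ by $j^{-1}\log\sum_{l\le j}e^{jS_l}$.
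The resulting functions lie in $\cD_\eps$ and converge to $F$ in $\cH$ as
$j\to\infty$. The derivatives of this smoothed maximum with respect to the
values in any one slab are nonnegative, and their sum is at most one. By
\eqref{eq:form}, the energies are bounded by
$2N(\sum_i\|\partial_if\|_\infty)^2$. Since the form is closed, the claim
follows.

\smallskip
\noindent\textbf{Step 4. Cylinder functions are a core.}
Let $\psi(x)=x^2/(1+x)=x-1+(1+x)^{-1}$. For $F$ as in Step 3, the forms of $A_I$
and $\bar A_I$ agree at $F$, so \eqref{eq:resolvent} gives
\[
 \sum_I\langle F,\psi(\bar A_I)F\rangle
 \le\sum_I\langle F,\psi(A_I)F\rangle=:\Psi_\eps(F).
\]
For each $K$ we have $\psi(x)\le C_K(1-e^{-x})^2+x\ind_{x>K}$. As the $A_I$
commute and sum to $A$,
\[
 \Psi_\eps(F)\le C_K\sum_I\|(1-Q_1^I)F\|^2+\langle F,A\ind_{A>K}F\rangle.
\]
The first term vanishes as $\eps\downarrow0$ by \eqref{eq:drift} and
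\eqref{eq:second}. The second vanishes as $K\to\infty$ by Step 2. Hence
$\Psi_\eps(F)\to0$.

Write $e^{-\tau x}=1-\tau x+\phi(x)$, so that $0\le\phi\le C_\tau\psi$. For
$F,G$ as in Step 3, telescoping gives
\[
 \langle F,(e^{-\tau A}-e^{-\tau\bar A^\eps})G\rangle
 =\sum_I\langle U_IF,(e^{-\tau A_I}-e^{-\tau\bar A_I})G\rangle
 =\sum_I\langle U_IF,(\phi(A_I)-\phi(\bar A_I))G\rangle,
\]
where $U_I$ is a contraction acting on the factors other than $\cH_I$, and the
last expression is read in the sense of forms. The linear terms cancel because
$U_IF$ and $G$ lie in the form domain of $\bar A_I$. By Cauchy--Schwarz, the sum
is at most $2C_\tau(\Psi_\eps(F)\Psi_\eps(G))^{1/2}$ in absolute value. Thus
$e^{-\tau\bar A^\eps}G\to Q_\tau G$ weakly. These functions lie in $\cD$ and
have energy at most $\|G\|^2/\tau$, so $Q_\tau G\in\cD$. Since $Q_\tau$ is
bounded from $\cH$ to the form domain, $Q_\tau\cH\subset\cD$. Finally,
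$Q_\tau G\to G$ in the form norm as $\tau\downarrow0$, for every $G$ in the
form domain of $A$. That domain is therefore $\cD$.

\smallskip
\noindent\textbf{Step 5. Convergence and symmetries.}
The operator $A$ is now determined by \eqref{eq:form}. All subsequential limits
have the same law, and convergence follows from tightness. The static rescaling
in \eqref{eq:scaling} preserves $\mathsf P$ and $\cC$, and multiplies $\cE$ by
$\lambda^{-2}\lambda^3=\lambda$. This proves the scale invariance. In the same
way, translations and shears of $\cL^\tau-d$ preserve the law of the process.
\end{proof}

\section{Stability of geodesics in thin slabs}\label{sec:slabs}

Lemma~\ref{lem:dyn}(b) concerns deterministic endpoints, while a long geodesic
enters and leaves a slab at random points. We trap it between two reference
geodesics which have endpoints on a grid and which coalesce.

\subsection{Good crossings}

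Fix $\delta\in(0,1/8]$. For $a,b\in\ZZ$, an \emph{$(a,b)$-crossing} is a
geodesic of $\cL$ from $[a,a+1]\times\{0\}$ to $[b,b+1]\times\{1\}$ which is the
only geodesic between its endpoints. For $h\in(0,1)$, let $\Coal_h(a,b)$ be the
event that every $(a,b)$-crossing $\pi$ satisfies $\sup|\pi-a|\le1/h$ and agrees
on $[2\delta,1-2\delta]$ with every geodesic from $(x,\delta)$ to $(y,1-\delta)$
for which
\[
 |x-\pi(\delta)|\le2h,\qquad|y-\pi(1-\delta)|\le2h.
\]
The \emph{reference pairs} are the elements of the finite set
\[
 \cV_h(a)=\{(x,\delta;y,1-\delta):x,y\in h\ZZ\cap[a-3/h,a+3/h]\}.
\]
We transfer these definitions to other slabs by translation and KPZ scaling.

\begin{lemma}\label{lem:coal}
For all $a,b$, we have $\PP(\Coal_h(a,b))\to1$ as $h\downarrow0$.
\end{lemma}
\begin{proof}
We use a compactness argument as in \cite[Appendix B]{BSS22}. By
Lemma~\ref{lem:static}(c), the crossings are uniformly bounded, and any sequence
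of them has a subsequence that is constant on $[\delta,1-\delta]$. So they have
only finitely many restrictions to this interval. Each restriction is a unique
geodesic. By Lemma~\ref{lem:static}(c) again, it agrees on
$[2\delta,1-2\delta]$ with all geodesics whose endpoints are close enough to its
own. Thus, almost surely, $\Coal_h(a,b)$ holds for all small $h$.
\end{proof}

The next lemma is a Peierls-type estimate. It says that a path of reasonable
weight cannot often select unlikely local configurations.

\begin{lemma}[Most crossings are good]\label{lem:peierls}
For each $\eta>0$ there are $K,p_0>0$ with the following property. Let
$\cF_1,\dots,\cF_M$ be independent $\sigma$-algebras such that the restriction
of $\cL$ to $[i-1,i]$ is $\cF_i$-measurable. Let $E_i(a,b)\in\cF_i$ have
probability at least $1-p_0$ whenever $|a-b|\le K$. Then, outside an event in
$\bigvee_i\cF_i$ of probability at most $(2M+1)e^{-M}$, every sequence
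$x_0,\dots,x_M$ with
\begin{equation}\label{eq:reasonable}
 |x_0|\le M,\qquad\sum_{i=1}^M\cL(x_{i-1},i-1;x_i,i)\ge-M
\end{equation}
has at most $\eta M$ indices $i$ for which
$E_i(\lfloor x_{i-1}\rfloor,\lfloor x_i\rfloor)$ fails.
\end{lemma}
\begin{proof}
Let $\xi_i(a,b)$ be the supremum of $\cL(x,i-1;y,i)$ over $x\in[a,a+1]$ and
$y\in[b,b+1]$. By shear invariance and Lemma~\ref{lem:static}(a),
$C_0=\sum_b\|e^{\xi_i(a,b)}\|_2$ is finite, and it does not depend on $a$ or
$i$. Set $\lambda=(2+\log(C_0+1))/\eta$. By Cauchy--Schwarz, we can choose
$K,p_0$ so that $e^\lambda\sum_b\EE[e^{\xi_i(a,b)}\ind_{E_i(a,b)^c}]\le1$. For
fixed $a_0$, independence gives
\[
 \EE\sum_{a_1,\dots,a_M}\ \prod_{i=1}^M
 \exp\bigl\{\xi_i(a_{i-1},a_i)+\lambda\ind_{E_i(a_{i-1},a_i)^c}\bigr\}
 \le(C_0+1)^M.
\]
A sequence violating the conclusion makes this sum at least
$e^{(\lambda\eta-1)M}$. Apply Markov's inequality and sum over $|a_0|\le M$.
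\end{proof}

\subsection{Most slabs are stable}

Fix $u$ and $\tau$. For a slab $I=[s,s+\eps]$ inside the lifetime of $u$, put
$s_-=s+\delta\eps$ and $s_+=s+(1-\delta)\eps$. Call $I$ \emph{stable} if every
time-$\tau$ BLPP geodesic $\pi$ between rescaled points $(x,s_-)$ and $(y,s_+)$
with
\begin{equation}\label{eq:close}
 |x-\Gamma_u^0(s_-)|\le\eps^{7/10},\qquad|y-\Gamma_u^0(s_+)|\le\eps^{7/10}
\end{equation}
satisfies $|\pi\cap\Gamma_u^0|_n\ge(1-7\delta)\eps$. Let $U_n(\eps,\theta)$
count the slabs of the shifted partition $\theta+\cP_\eps$ that lie in the
lifetime of $u$ and are not stable.

\begin{lemma}\label{lem:stable}
As $\eps\downarrow0$, we have $\limsup_n\eps\,\EE U_n(\eps,\theta)\to0$,
uniformly in $\theta$.
\end{lemma}
\begin{proof}
Fix $\eta>0$ and take $K,p_0$ from Lemma~\ref{lem:peierls}. Choose $h$ so that
$\PP(\Coal_h(a,b))\ge1-p_0/2$ for $|a-b|\le K$. For fixed $\eps,\theta$, pass to
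a subsequence realising the upper limit. Take a convergent coupling for $L_n^0$
in which $|\Gamma_v^0\setminus\Gamma_v^\tau|_n$ also converges, to $\Delta_v$
say, for each reference pair $v$ of each slab. The limiting variables attached
to different slabs are independent.

In each slab, let $E(a,b)$ be the event that $\Coal_h(a,b)$ holds and that
$\Delta_v\le\delta\eps$ for all $v\in\cV_h(a)$. By Lemma~\ref{lem:dyn}(b),
$\EE\Delta_v\le\eps\,\omega(\tau\eps^{1/3})$. Hence $\PP(E(a,b))\ge1-p_0$ for
$|a-b|\le K$, once $\eps$ is small. There are $M\asymp1/\eps$ slabs. When they
are rescaled to unit height, the initial position of $\gamma_u$ and its weight
across them are of order $\eps^{-2/3}$ and $\eps^{-1/3}$. So
\eqref{eq:reasonable} holds with probability tending to one. By
Lemma~\ref{lem:peierls}, the event $E(a,b)$ selected by $\gamma_u$ fails in at
most $(\eta+o(1))M$ slabs on average.

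It remains to show that a slab where this event holds is stable for all large
$n$. Choose reference pairs $v_-$ and $v_+$ whose endpoints lie to the left and
to the right, respectively, of $\gamma_u(s_-)$ and $\gamma_u(s_+)$, at distances
between $h\eps^{2/3}$ and $2h\eps^{2/3}$. Their geodesics overlap for a duration
of at least $(1-4\delta)\eps$. By Lemma~\ref{lem:staticoverlap} and the bounds
on $\Delta_{v_\pm}$, the set
\[
 S=\Gamma_{v_-}^0\cap\Gamma_{v_+}^0\cap\Gamma_{v_-}^\tau\cap\Gamma_{v_+}^\tau
\]
has $|S|_n\ge(1-7\delta)\eps$ for large $n$. We may assume
$\eps^{7/10}<h\eps^{2/3}/2$. Then, for large $n$, the endpoints in
\eqref{eq:close} lie between those of $v_-$ and $v_+$. By planarity and
uniqueness of the reference geodesics, $\pi$ lies between $\Gamma_{v_-}^\tau$
and $\Gamma_{v_+}^\tau$, and so contains $S$. Likewise $\Gamma_u^0$ contains $S$.
The slab is thus stable. Now use Fatou's lemma and let $\eta\downarrow0$.
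\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Write $u=(p;q)$. By \eqref{eq:length}, slabs within distance $\xi$ of the ends
of the lifetime contribute at most $C(\xi+\eps)$. Consider any other slab $I$ in
the lifetime. We claim that the positions of $\Gamma_u^{\tau,I}$ at $s_\pm$
satisfy \eqref{eq:close} with probability tending to one, uniformly in $I$, as
$n\to\infty$ and then $\eps\downarrow0$.

Let $Y$ be the profile of Lemma~\ref{lem:dyn}(c) at $s'=s_\pm$, and let
$Y^{\tau,I}$ be its perturbed version. By \eqref{eq:rotation} with $p=20$,
\[
 \limsup_n\PP\Bigl(\max_{x\in\eps\ZZ\cap[-R,R]}
 |Y^{\tau,I}(x)-Y(x)|>\eps^{2/5}\Bigr)
 \le C_{R,\tau}\,\eps^{-1}\eps^{10}\eps^{-8}\longrightarrow0.
\]
Both profiles have the static law. By the H\"older continuity in
Lemma~\ref{lem:static}(a), with probability tending to one they oscillate by at
most $\eps^{2/5}$ between neighbouring mesh points. Their maximisers lie in
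$[-R,R]$, except with a probability that is small for large $R$. On these
events, $Y(\Gamma_u^{\tau,I}(s'))\ge\max Y-6\eps^{2/5}$. The claim follows from
Lemma~\ref{lem:dyn}(c), because $\eps^{2/5}/\eps^{7/20}\to0$.

On the rows of $[s_-,s_+]$, the path $\Gamma_u^{\tau,I}$ is a time-$\tau$
geodesic. If $I$ is stable and \eqref{eq:close} holds, then
$|\Gamma_u^0\triangle\Gamma_u^{\tau,I}|_{n,I}\le14\delta\eps+o(1)$. By
Lemma~\ref{lem:stable}, the iterated upper limit in the proposition is at most
$C(\xi+\delta)$. Let $\xi,\delta\downarrow0$.
\end{proof}

This completes the proof of Theorem~\ref{thm:limit}. The same lemma also
identifies the limit of the overlap between different dynamical times.

\begin{proposition}[Convergence of overlaps]\label{prop:overlap}
In a convergent coupling for $(L_n^0,L_n^\tau)$, we have
$|\Gamma_u^0\cap\Gamma_v^\tau|_n\to|\gamma_u^0\cap\gamma_v^\tau|$ in $L^1$.
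Consequently, for $\tau\le\tau'<\infty$,
\begin{equation}\label{eq:covfinite}
 \Cov\bigl(\cL^0(u),\cL^\tau(v)-\cL^{\tau'}(v)\bigr)
 =\int_\tau^{\tau'}\EE|\gamma_u^0\cap\gamma_v^\sigma|\,d\sigma.
\end{equation}
\end{proposition}
\begin{proof}
Let $S=\{s:\gamma_u^0(s)=\gamma_v^\tau(s)\}$. As in
Lemma~\ref{lem:staticoverlap}, the upper limit of the overlap is almost surely
at most $|S|$. It suffices to prove the matching lower bound in expectation. For
large $n$, each stable slab with $s_-,s_+\in S$ contributes at least
$(1-7\delta)\eps$ to the overlap. Average over $\theta\in[0,1]$ and apply
Lemma~\ref{lem:stable} to get
\[
 \liminf_n\EE|\Gamma_u^0\cap\Gamma_v^\tau|_n
 \ge(1-7\delta)\,\EE\int\ind_S(s)\ind_S\bigl(s+(1-2\delta)\eps\bigr)ds-o(1)
\]
as $\eps\downarrow0$. The integral tends to $|S|$, and $\delta$ is arbitrary.
Finally, \eqref{eq:covfinite} is the limit of \eqref{eq:cov}.
\end{proof}

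\section{Proof of the mixing theorem}\label{sec:mixing}

We now use the scales \eqref{eq:scales}. Write $\cL=\cL^0$, $\sT=\cL(u_0)$ and
$\gamma=\gamma_{u_0}^0$. A prime denotes the same object for $\cL'=\cL^{2\tau}$.
Let
\[
 D=\RR\times[r^{1/4},1-r^{1/4}],\qquad D_0=\{(x,s)\in D:|x|\le\sqrt\Lambda\}.
\]
Throughout, $q=(x,s)$. We measure the proximity of $\gamma$ and $\gamma'$ by
\[
 \cN_q(w)=\{|\gamma(s)-x|\le w\},\qquad
 \kappa(\rho)=\int_D\PP\bigl(\cN_q(\rho^2)\cap\cN_q'(\rho^2)\bigr)dq
 =\int_D\|Q_\tau\ind_{\cN_q(\rho^2)}\|^2dq.
\]
For $\lambda\ge1$, the event $\cN_q(\lambda^2\rho^2)$ is covered by at most
$2\lambda^2$ events $\cN_{\tilde q}(\rho^2)$, where the $\tilde q$ are fixed
horizontal translates of $q$. Also, $\kappa(1)\ge\int_D\PP(\cN_q(1))^2dq\ge c$.
Since $Q_\tau$ preserves positivity, Minkowski's inequality gives
\begin{equation}\label{eq:doubling}
 \kappa(\lambda\rho)\le4\lambda^4\kappa(\rho),\qquad\kappa(r)\ge cr^4.
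\end{equation}
In particular, negligible errors are much smaller than $\kappa(r)$.

\subsection{The local-typicality input}

Let $J_q=[s-\Lambda^{15}\eps,s+\Lambda^{15}\eps]$. An event, possibly on an
extension of the probability space, is \emph{local at $q$} if it is independent
of the restrictions of $(\cL,\cL')$ to the two half-lines outside $J_q$, taken
jointly. We prove the following in Section~\ref{sec:near}.

\begin{proposition}[Rare local events]\label{prop:transfer}
There is a function $e$ on $D_0$ with
$\int_{D_0}e(q)\,dq\le\Lambda^{-7}\kappa(r)$ such that, for each $q\in D_0$ and
each event $\cB$ local at $q$ with $\PP(\cB)\le\zeta$,
\[
 \PP\bigl(\cN_q(2\Lambda^2r^2)\cap\cN_q'(2\Lambda^2r^2)\cap\cB\bigr)\le e(q).
\]
\end{proposition}

We need regularity at two levels. For $q\in D_0$, let $\gamma_q$ be the
concatenation of the geodesics from $(0,0)$ to $q$ and from $q$ to $(0,1)$. Let
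$\cR_q$ be the event that
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item $|\cL(v)-d(v)|\le\Lambda^3\ell^{1/3}$ for all $v$ of duration
$\ell\ge\eps$ with endpoints in $[-\Lambda,\Lambda]\times[0,1]$;
\item $\sup|\gamma|\le\sqrt\Lambda/2$, and both $\gamma$ and $\gamma_q$
oscillate by at most $\Lambda^2\ell^{2/3}$ on every interval of length
$\ell\in[r^3,r^{3/2}]$.
\end{enumerate}
Then $\PP(\cR_q^c)\le\negl$. Indeed, apply Lemma~\ref{lem:static} with
$\mathsf C\le\Lambda$ and, for each of the three geodesics after a shear and a
rescaling, with $\mathsf C'\le\sqrt\Lambda/2$. The shears contribute at most
$\ell\sqrt\Lambda\,r^{-1/4}\le\ell^{2/3}$ to the oscillation.

Losing powers of $\Lambda$ would be too costly, so we also define a finer event.
Let $\cB_q(\cL)$ be the event that $|\cL(v)-d(v)|>k(\ell\vee\eps)^{1/3}$ for
some $v$, of duration $\ell$, with endpoints in
\[
 [x-\Lambda^{20}r^2,x+\Lambda^{20}r^2]\times[s,s+\Lambda^{15}\eps].
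\]
After centring at $q$ and rescaling $\eps$ to one, this requires
$\mathsf C\ge ck/(\log\Lambda)^2=c\log\Lambda$ in Lemma~\ref{lem:static}(a).
Hence $\PP(\cB_q(\cL))\le\zeta/4$.

\begin{lemma}\label{lem:fine}
On $\cR_q\cap\cN_q(2\Lambda^2r^2)\setminus\cB_q(\cL)$, we have
\[
 \sup_{t\in[s,s+\eps]}|\gamma(t)-\gamma(s)|\le C\sqrt k\,r^2,\qquad
 \cL(\gamma(s),s;\gamma(s+\eps),s+\eps)\ge-Ckr.
\]
\end{lemma}
\begin{proof}
Put $\ell_j=2^j\eps$ for $0\le j\le j_*$, where $\Lambda^6\le2^{j_*}<2\Lambda^6$.
By (R2), the graph of $\gamma$ over $[s,s+\ell_{j_*}]$ lies in the window
defining $\cB_q$. Suppose that $\gamma$ deviates by $\Delta$ from its chord over
$[s,s+\ell_j]$ at some time. Splitting at that time lowers $d$ by at least
$4\Delta^2/\ell_j$, while $\cL$ is additive along $\gamma$. Thus
$4\Delta^2/\ell_j\le3k\ell_j^{1/3}$, and $|\Delta|\le\sqrt k\,\ell_j^{2/3}$. The
slopes $\sigma_j$ of the chords therefore satisfy
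$|\sigma_{j-1}-\sigma_j|\le2\sqrt k\,\ell_j^{-1/3}$. By (R2),
$|\sigma_{j_*}|\le\Lambda^2\ell_{j_*}^{-1/3}\le1/r$. Summing gives
$|\sigma_0|\le C\sqrt k/r$, and both bounds follow.
\end{proof}

\subsection{From covariance to proximity}

\begin{lemma}\label{lem:ES}
We have $V(2\tau)\le C\Lambda^6r^{1/6}+Ck^4r^{-3}\kappa(r)$.
\end{lemma}
\begin{proof}
\textbf{Step 1. Resampling blocks.}
Fix a translate $\mathbb G$ of the lattice $r^2\ZZ\times\eps\ZZ$. The boxes
$[x,x+r^2)\times(s,s+\eps]$, for $q\in\mathbb G\cap D_0$, tile a rectangle. We
complete them to a finite partition of the plane using three more blocks: the
half-plane below the rectangle, the half-plane above it, and the remainder at
its sides. The map $(z,m)\mapsto((z-m)/(2n^{2/3}),m/n)$ turns this into a
partition of $\RR\times\ZZ$.

For a block $b$, let the superscript $b$ indicate that the increments in $b$ are
taken from an independent copy of the OU process. Put $X^\sigma=L_n^\sigma(u_0)$.
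Given both OU processes at rescaled time $\tau$, their states at times $0$ and
$2\tau$ are independent and identically distributed. The Efron--Stein inequality
for $P_\tau X$ therefore reads
\begin{align*}
 \Cov(X^0,X^{2\tau})=\Var(P_\tau X)
 &\le\frac12\sum_b\EE\bigl[(X^0-X^{0,b})(X^{2\tau}-X^{2\tau,b})\bigr]\\
 &\le\sum_b\EE\bigl[(X^0-X^{0,b})_+(X^{2\tau}-X^{2\tau,b})_+\bigr].
\end{align*}
The second line uses $yz\le y_+z_++y_-z_-$ and the symmetry between the two
copies of the noise in $b$. Take a convergent coupling of all these
environments along a subsequence. We obtain directed landscapes
$\cL,\cL',\cL^b,\cL'^b$ such that
\begin{equation}\label{eq:ES}
 V(2\tau)\le\sum_b\EE[\Delta_b\Delta_b'],\qquad
 \Delta_b=\bigl(\cL(u_0)-\cL^b(u_0)\bigr)_+.
\end{equation}
This whole family has independent restrictions to disjoint time intervals. By
convergence of geodesics, $\Delta_b=0$ unless the graph of $\gamma$ meets the
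closure of $b$. Moreover, $\cL$ and $\cL^b$ agree outside the time span of $b$.
Hence $\Delta_b\le|\cL(v)-\cL^b(v)|$, where $v$ is the pair of points at which
$\gamma$ enters and leaves that time span.

\smallskip
\noindent\textbf{Step 2. Bounding the terms.}
There are at most $r^{-6}$ blocks, and the $\Delta_b$ have bounded moments. So
we may discard events of negligible probability, and assume (R1) for all four
landscapes and (R2) for $\gamma,\gamma'$. The side block then contributes
nothing, and each half-plane contributes at most $C\Lambda^6r^{1/6}$.

For the box $b$ at $q$, (R1) and (R2) give
$\Delta_b\le2\Lambda^3r\,\ind_{\cN_q(2\Lambda^2r^2)}$. Let $\cB$ be the union of
the events $\cB_q$ for $\cL,\cL',\cL^b,\cL'^b$. It is local at $q$ and has
probability at most $\zeta$. Outside $\cB$, Lemma~\ref{lem:fine} gives the
better bound $\Delta_b\le2kr\,\ind_{\cN_q(kr^2)}$. The same bounds hold for
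$\Delta'_b$. By Proposition~\ref{prop:transfer},
\[
 \EE[\Delta_b\Delta_b']\le
 4k^2r^2\,\PP\bigl(\cN_q(kr^2)\cap\cN_q'(kr^2)\bigr)+4\Lambda^6r^2e(q)+\negl.
\]
Insert this in \eqref{eq:ES} and average over the translate $\mathbb G$, which
replaces $\sum_q$ by $r^{-5}\int_{D_0}dq$. The lemma follows, since
$\kappa(\sqrt k\,r)\le4k^2\kappa(r)$.
\end{proof}

\subsection{From proximity to overlap}

\begin{lemma}\label{lem:lower}
We have $\kappa(r)\le Ck^6r^2\,\sO(2\tau)$.
\end{lemma}
\begin{proof}
\textbf{Step 1. A few routes determined by $\cL^\tau$.}
Take $\delta=1/8$ and $\eta=1/2$, and choose $K,p_0,h$ as in the proof of
Lemma~\ref{lem:stable}. Fix $q\in D_0$ and divide $[s,s+\eps]$ into
$M=\lceil k^2\rceil$ equal slabs. By \emph{local coordinates} we mean those in
which $q$ is the origin and these slabs have unit height. In each slab, let
$E(a,b)$ be the event that $\Coal_h(a,b)$ holds for $\cL$ and that, for every
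$v\in\cV_h(a)$, the paths $\gamma_v^0$ and $\gamma_v^\tau$ differ for a local
duration of at most $\delta$. By Lemma~\ref{lem:dyn}(b) and
Proposition~\ref{prop:overlap}, this duration has mean at most
\[
 \omega\bigl(\tau(\eps/M)^{1/3}\bigr)=\omega(M^{-1/3}),
\]
which tends to zero as $\tau\to\infty$. So Lemma~\ref{lem:peierls} applies. Let
$\cB$ be the union of its exceptional event and $\cB_q(\cL)$. This event is
local at $q$, and $\PP(\cB)\le(2M+1)e^{-M}+\zeta/4\le\zeta$.

Consider the reference pairs $v$ of the $M$ slabs whose local spatial
coordinates are at most $kM^{2/3}$ in absolute value. For $t\in[s,s+\eps]$, let
$\cU_q(t)$ be the set of the positions $\gamma_v^\tau(t)$, in the original
coordinates, that lie within $kr^2$ of $x$. This set is determined by
$\cL^\tau$, and it has at most $C(kM^{2/3})^2\le k^5$ points.

On $\cR_q\cap\cN_q(r^2)\setminus\cB$, Lemma~\ref{lem:fine} shows that in local
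coordinates $\gamma$ starts within $M^{2/3}$ of the origin, stays within
$C\sqrt kM^{2/3}$ of it, and has weight at least $-CkM^{1/3}\ge-M$. Thus the
event $E(a,b)$ selected by $\gamma$ holds in at least half of the slabs. In each
of these, $\gamma$ follows one of the chosen $\gamma_v^0$ for a fraction
$1-4\delta$ of the slab, and hence follows $\gamma_v^\tau$ for a fraction
$1-5\delta=3/8$. Therefore
\begin{equation}\label{eq:funnel}
 \int_s^{s+\eps}\ind_{\{\gamma(t)\in\cU_q(t)\}}\,dt\ge\eps/6
 \qquad\text{on }\cR_q\cap\cN_q(r^2)\setminus\cB.
\end{equation}

\smallskip
\noindent\textbf{Step 2. Conditioning on the middle time.}
By Theorem~\ref{thm:limit}, $\cL$ and $\cL'$ are independent and identically
distributed given $\cL^\tau$. Using a regular conditional law, put
\[
 m_t(y)=\PP(\gamma(t)=y\mid\cL^\tau),\qquad W_q=\PP(\cN_q'(r^2)\mid\cL^\tau).
\]
Then
\[
 \sO(2\tau)=\int_0^1\EE\sum_ym_t(y)^2\,dt,\qquad\kappa(r)=\int_D\EE W_q^2\,dq.
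\]
Multiply \eqref{eq:funnel} by the indicator of $\cN'_q(r^2)$, take expectations
and integrate over $D_0$. The event $\cB$ is controlled by
Proposition~\ref{prop:transfer}. The event $\cR_q^c$ and, by
Lemma~\ref{lem:static}(b), the region $D\setminus D_0$ contribute negligibly to
$\kappa(r)$. We get
\[
 \frac{\eps\kappa(r)}{12}
 \le\int_{D_0}\int_s^{s+\eps}\EE\sum_{y\in\cU_q(t)}W_q\,m_t(y)\,dt\,dq
 \le\bigl(\eps k^5\kappa(r)\bigr)^{1/2}\bigl(2kr^2\eps\,\sO(2\tau)\bigr)^{1/2}.
\]
The last step is Cauchy--Schwarz. It uses that, for given $(y,t)$, the set of
$q$ with $y\in\cU_q(t)$ has area at most $2kr^2\eps$. Rearranging proves the
lemma.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing} and Corollary~\ref{cor:sharp}
assuming Proposition~\ref{prop:transfer}]
By \eqref{eq:covfinite}, $V$ is absolutely continuous with $V'=-\sO$. It is
strictly positive by the spectral theorem, since $Q_\tau=e^{-\tau A}$.
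Lemmas~\ref{lem:ES} and~\ref{lem:lower} give, for almost every large $\sigma$,
\[
 V(\sigma)\le\sigma^{-1/7}-C(\log\log\sigma)^{30}\,\sigma V'(\sigma).
\]
If $V(\tau)\le2\tau^{-1/14}$, then \eqref{eq:rate} holds. Otherwise
$V(\sigma)\ge2\sigma^{-1/7}$ throughout $[\sqrt\tau,\tau]$, and on this interval
$-(\log V)'(\sigma)\ge c\sigma^{-1}(\log\log\tau)^{-30}$. Integrating proves
\eqref{eq:rate}.

By the symmetries of the process,
$\Cov(\cL^0(u),\cL^\tau(u))=\ell^{2/3}V(\tau\ell^{1/3})$ for $u$ of duration
$\ell$. Since $Q_\tau\ge0$, Cauchy--Schwarz gives
$\Cov(\cL^0(u),\cL^\tau(v))\to0$ for all $u,v$. Now \eqref{eq:covfinite} implies
\eqref{eq:covlimit}.

For $F,G\in\cC$, two applications of \eqref{eq:cov} with $\tau'=\infty$ give
\[
 |\Cov(F_n^0,G_n^\sigma)|\le
 C_{F,G}\sum_{i,j}\Cov\bigl(L_n^0(u_i),L_n^\tau(v_j)\bigr),
 \qquad\sigma\ge\tau,
\]
because overlaps are nonnegative. The right side vanishes as $n\to\infty$ and
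then $\tau\to\infty$. Taking $\sigma=\tau$ proves that $\cL^0$ and $\cL^\tau$
are asymptotically independent. Taking $\sigma=\tau_n\to\infty$ proves the same
for $L_n^0$ and $L_n^{\tau_n}$, and the correlation in
Corollary~\ref{cor:sharp} then vanishes by the moment bounds. Conversely, if
$\tau_n\to\tau<\infty$ along a subsequence, that correlation tends to
$V(\tau)/V(0)>0$ along it.
\end{proof}

\section{From near-geodesics to geodesics}\label{sec:near}

Only Proposition~\ref{prop:transfer} is left. Whether $\gamma$ passes near $q$
depends strongly on the slab $J_q$. Whether it \emph{almost} does so can be read
from outside the slab. We therefore consider the deficit at $q$ and the
corresponding analogue of $\kappa$:
\[
 \sT_q=\cL(0,0;q)+\cL(q;0,1),\qquad Z_q=\sT-\sT_q,\qquad
 \nu(\rho)=\int_D\PP(Z_q\le\rho,\ Z_q'\le\rho)\,dq.
\]
The parabolic cost of passing through $q$ is at least $4x^2$, so one-point tails
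give $\PP(Z_q\le1)\le Ce^{-c|x|^3}$. Hence $\nu(\rho)\le C$ for $\rho\le1$, and
$D\setminus D_0$ contributes negligibly to it. We shall prove that $\nu$ exceeds
$\kappa$ by at most a power of $\Lambda$.

\subsection{Conditioning outside a slab}

We need a form of spatial mixing. Estimates of this kind are well known; see,
for example, \cite{HP24}.

\begin{lemma}\label{lem:space}
Let $w\ge1$. If $E_1$ and $E_2$ are determined by $\cL(\cdot,0;\cdot,1)$ on
$[-w,w]^2$ and on $(-\infty,-3w]^2\cup[3w,\infty)^2$ respectively, then
$|\PP(E_1\cap E_2)-\PP(E_1)\PP(E_2)|\le Ce^{-cw^3}$.
\end{lemma}
\begin{proof}
From a Brownian environment, form a first copy by resampling outside the
rescaled strip $|x|<2w$, and a second by independently resampling inside it. The
two copies are independent. Suppose that, in all three environments, the
geodesics from $(jw,0)$ to $(jw,1)$ stay within $w/2$ of $jw$, for
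$j=\pm1,\pm3$. By the ordering of geodesics, the original passage values then
agree with the first copy on the first set and with the second copy on the
second set. By Lemmas~\ref{lem:static}(b) and~\ref{lem:conv}, these equalities
hold in any joint subsequential limit with probability at least $1-Ce^{-cw^3}$.
\end{proof}

Fix $q\in D_0$ and $\rho\in[r,r^{1/2}]$. Put $t_\pm=s\pm\rho^3$ and
$w=\Lambda^2\rho^2$. Let $\cF$ be generated by $\cL$ outside $[t_-,t_+]$. With
$f(y)=\cL(0,0;y,t_-)$ and $g(z)=\cL(z,t_+;0,1)$, define the $\cF$-measurable
variables
\begin{align*}
 \bar\sT&=\max_{|y|,|z|\le\Lambda}\bigl[f(y)+d(y,t_-;z,t_+)+g(z)\bigr],\\
 \bar\sT_q&=\max_{|y-x|,|z-x|\le w}\bigl[f(y)+d(y,t_-;q)+d(q;z,t_+)+g(z)\bigr].
\end{align*}
On $\cR_q$, replacing $d$ by $\cL$ in these maxima gives $\sT$ and $\sT_q$, by
(R2). By (R1), it changes each maximum by at most $2\Lambda^3\rho$. So the event
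$\Omega=\{\bar\sT-\bar\sT_q\le5\Lambda^3\rho\}\in\cF$ satisfies
\begin{equation}\label{eq:sandwich}
 \{Z_q\le\rho\}\cap\cR_q\ \subset\ \Omega\cap\cR_q\ \subset\
 \{Z_q\le\Lambda^4\rho\}.
\end{equation}

Set $\alpha=\Lambda^{-100}/2$ and $\beta=\PP(Z_q\le\rho\mid\cF)$. Let
\[
 \cA=\{\beta>\alpha\}\cap\{\PP(\cR_q^c\mid\cF)\le r\}.
\]
By Markov's inequality, the second event fails with negligible probability.

\begin{lemma}[Finite energy]\label{lem:energy}
There is a constant $C_1$ such that $\PP(\cN_q(4w)\mid\cF)\ge\Lambda^{-C_1}$ on
$\cA$.
\end{lemma}
\begin{proof}
Condition on $\cF$, which leaves the law of the slab unchanged. Let
$\sT_{\rm far}$ be the supremum of $f(y)+\cL(y,t_-;z,t_+)+g(z)$ over pairs with
$y,z\ge x+3w$ or $y,z\le x-3w$. Cover $[x-w,x+w]$ by $O(\Lambda^2)$ intervals of
length $\rho^2$. By shear invariance and Lemma~\ref{lem:static}(a), there is
$m=C(\log\Lambda)^{2/3}$ such that, with probability at least $1-\alpha/4$,
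\[
 (\cL-d)(y,t_-;q)\le m\rho\quad\text{and}\quad(\cL-d)(q;y,t_+)\le m\rho
 \qquad\text{for all }|y-x|\le w.
\]
If also $\cR_q$ holds and $Z_q\le\rho$, then
$\sT_{\rm far}\le\sT\le\sT_q+\rho\le\bar\sT_q+(2m+1)\rho$. Hence, on $\cA$, the
event
\[
 E_2=\{\sT_{\rm far}\le\bar\sT_q+(2m+1)\rho\}
\]
has conditional probability at least $\alpha-\alpha/4-r\ge\alpha/2$.

Let $(y_*,z_*)$ attain $\bar\sT_q$, and put
$E_1=\{(\cL-d)(y_*,t_-;z_*,t_+)>(2m+1)\rho\}$. Its conditional probability is at
least $ce^{-Cm^{3/2}}\ge\Lambda^{-C}$. By Lemma~\ref{lem:space}, $E_1$ and $E_2$
are conditionally independent up to an error $Ce^{-c\Lambda^6}$. On
$E_1\cap E_2$, the reverse triangle inequality for $d$ gives
$\sT>\bar\sT_q+(2m+1)\rho\ge\sT_{\rm far}$. So $(\gamma(t_-),\gamma(t_+))$ is
not one of the pairs defining $\sT_{\rm far}$. On $\cR_q$, this forces
$|\gamma(s)-x|\le4w$. The conditional probability of $\cN_q(4w)$ is thus at
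least $\alpha\Lambda^{-C}/2-Ce^{-c\Lambda^6}-r$.
\end{proof}

\subsection{The recursion over scales}

\begin{lemma}\label{lem:nu}
There is a constant $C_2$ such that $\nu(\Lambda^9r)\le\Lambda^{C_2}\kappa(r)$.
\end{lemma}
\begin{proof}
Keep $q$ and $\rho$ as above. The pair $(\cL,\cL')$ inside the slab is
independent of the pair outside it, so $\PP(Z_q\le\rho\mid\cF\vee\cF')=\beta$.
Distinguish whether or not both $\beta$ and $\beta'$ exceed $\alpha$. Using
\eqref{eq:sandwich} twice, we obtain
\begin{align*}
 \PP(Z_q\vee Z_q'\le\rho)
 &\le\PP(\cA\cap\cA')+2\alpha\,\PP(\Omega\cap\Omega')+\negl\\
 &\le\PP(\cA\cap\cA')+\Lambda^{-100}\,\PP(Z_q\vee Z_q'\le\Lambda^4\rho)+\negl.
\end{align*}
The operator $Q_\tau$ preserves positivity and, being a tensor product, commutes
with conditioning on $\cF$. Lemma~\ref{lem:energy} therefore gives
\[
 \PP(\cA\cap\cA')=\|Q_\tau\ind_\cA\|^2
 \le\Lambda^{2C_1}\|Q_\tau\PP(\cN_q(4w)\mid\cF)\|^2
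 \le\Lambda^{2C_1}\|Q_\tau\ind_{\cN_q(4w)}\|^2.
\]
Integrate over $q$. Since $4w=(2\Lambda\rho)^2$, both parts of
\eqref{eq:doubling} yield
\begin{equation}\label{eq:recursion}
 \nu(\rho)\le\Lambda^C\kappa(\rho)+\Lambda^{-100}\nu(\Lambda^4\rho),
 \qquad r\le\rho\le r^{1/2}.
\end{equation}
Let $\rho_j=\Lambda^{9+4j}r$, and let $j_*$ be the first index with
$\rho_{j_*}>r^{1/2}$. Then $\rho_{j_*}\le1$ and $\Lambda^{4j_*}\ge r^{-1/6}$, so
that $\Lambda^{-100j_*}\le r^4$. Iterating \eqref{eq:recursion} gives
\[
 \nu(\rho_0)\le\Lambda^C\sum_{j<j_*}\Lambda^{-100j}\kappa(\rho_j)+Cr^4.
\]
By \eqref{eq:doubling}, $\kappa(\rho_j)\le4\Lambda^{36+16j}\kappa(r)$ and
$r^4\le C\kappa(r)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
On $\cR_q\cap\cN_q(2\Lambda^2r^2)$, the points $\gamma(s\pm\eps)$ are within
$3\Lambda^2r^2$ of $x$. Reroute $\gamma$ through $q$ between these two times. By
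(R1), this shows that $Z_q\le4\Lambda^3r+18\Lambda^4r\le\Lambda^5r$. Take
$\rho=\Lambda^5r$ in \eqref{eq:sandwich}, so that $[t_-,t_+]=J_q$. A local event
$\cB$ is independent of $\Omega\cap\Omega'$. Hence the probability in the
proposition is at most
\[
 \PP(\cB)\,\PP(\Omega\cap\Omega')+\negl
 \le\zeta\,\PP(Z_q\vee Z_q'\le\Lambda^9r)+\negl=:e(q).
\]
By Lemma~\ref{lem:nu},
$\int_{D_0}e(q)\,dq\le\zeta\Lambda^{C_2}\kappa(r)+\negl\le\Lambda^{-7}\kappa(r)$.
\end{proof}

\appendix
\section{Parameter choices and auxiliary results}\label{app}

In Section~\ref{sec:slabs}, the parameters are chosen in the order $\delta$,
$\eta$, $(K,p_0)$, $h$, $\eps$, $n$. In Section~\ref{sec:mixing},
$\delta,\eta,K,p_0,h$ are absolute constants, and the limit in $n$ in
Lemma~\ref{lem:ES} is taken with $\tau$ and the lattice fixed. The exponents
$C_1,C_2$ of Section~\ref{sec:near} are absorbed by $\zeta$. They do not affect
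the exponent in \eqref{eq:rate}, which comes from
$k^4\cdot k^6=(\log\log\tau)^{30}$.

\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
Input & Source & Use\\
\midrule
Tightness of the dynamics & \cite{Bha26a} & Theorem~\ref{thm:limit}\\
Overlap at small critical times & \cite{Bha26a} &
 \eqref{eq:gradstable}, Lemmas~\ref{lem:stable} and~\ref{lem:lower}\\
Twin peaks & \cite{Bha25} & Proposition~\ref{prop:thin}\\
Disjoint paths & \cite{DZ21} & Lemma~\ref{lem:staticoverlap}\\
Compactness and coalescence & \cite{DSV22} & Lemma~\ref{lem:coal}\\
Static convergence and tails & \cite{DOV22} & throughout\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
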